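# A stationary random metric on the square, through the critical and supercritical phases

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study first passage percolation on the unit square in the dyadic multiplicative cascade with log-normal factors. We prove that the metrics of depth $n$, multiplied by $\lambda^n$ with no further correction, converge in probability to a random metric that is stationary under the glueing of four independent copies. The only assumption is that crossing distances grow exponentially, and this assumption is necessary. It holds at criticality and in a supercritical phase, where the limit is a length space in which every dyadic square has infinite diameter.

## 1. Presentation

### 1.1 Introduction

Khristoforov, Kleptsyn and Triestino [KKT] begin their paper with a problem on the square. Attach independent factors to the dyadic subsquares, and use their products as a length element. Do the renormalized metrics converge? Is the normalization purely exponential, and is the limit stationary under glueing? They construct stationary metrics on hierarchical graphs, whose pieces are glued at single points. There they find a subcritical regime, and a supercritical one in which the space is connected but has infinite diameter. The square, whose pieces are glued along sides, is left open.

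We solve the problem for log-normal factors, in the whole range of parameters where a non-degenerate limit with finite distances can exist. The main point is that this range goes beyond the phase transition, where no continuity estimate is available.

The cascade metric on an interval was studied in [BS], and an upper bound for the distance exponent on the square was proved in [DGo]. For the Gaussian free field, the metric was constructed in [DDDF, GM] in the subcritical case, and in [DG1, DG2] in the critical and supercritical cases. These results do not apply to the cascade. It is invariant neither under translations nor under rotations, and its weights jump by unbounded factors across dyadic lines.

### 1.2 Random metrics defined by the cascade

A *square of level $k$* is a closed dyadic square of side $2^{-k}$ in the plane. Fix $\sigma>0$ and independent standard Gaussian variables $g_S$, indexed by the squares of level at least $1$. Put
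$$W_S=\exp\Big(\sigma\sum_{S'\supseteq S}g_{S'}\Big).$$
Let $\Gamma_n$ be the grid formed by the sides of the squares of level $n$. The length of an edge of $\Gamma_n$ is the smaller of the values $W_S$ on its two sides. For lengths *inside* a region, only the squares contained in that region are considered. We write $d_n$ for the distance inside $\Sigma=[0,1]^2$, and $V_\infty$ for the set of dyadic points of $\Sigma$.

Let $E_n$ be the length of the shortest path of $\Gamma_n$ from $[0,1]^2$ to the boundary of $[-1,2]^2$. Let $a_n$ be its median, and set
$$\chi=\chi(\sigma)=\liminf_{n\to\infty}\tfrac1n\log a_n .$$

### 1.3 The main result

**Theorem 1.** *Assume $\chi>0$ and put $\lambda=e^{-\chi}$. For all $x,y\in V_\infty$, the distances $\lambda^nd_n(x,y)$ converge in probability, and the limit $D$ is almost surely a finite metric on $V_\infty$.*

*This metric is stationary. Let $\Sigma_1,\dots,\Sigma_4$ be the quadrants of $\Sigma$, and let $D^{(i)}$ be the copy of $D$ built from the variables strictly below $\Sigma_i$. Then almost surely*
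$$D(x,y)=\inf\sum_l\lambda\,e^{\sigma g_{\Sigma_{i_l}}}D^{(i_l)}(z_{l-1},z_l),\tag{1.1}$$
*where the infimum is over finite chains from $x$ to $y$ in $V_\infty$ with $z_{l-1},z_l\in\Sigma_{i_l}$.*

Multiplying $D$ by one more independent factor $e^{\sigma g}$ gives a solution of the stationarity equation in the form used in [KKT]. The assumption cannot be removed.

**Theorem 2.** *There is $\sigma_*\in[\sqrt{(\log2)/2},\infty]$ such that $\chi>0$ if and only if $\sigma<\sigma_*$. If $\sigma\ge\sigma_*$, then $d_n(x,y)/a_n$ is not tight for distinct interior points $x,y\in V_\infty$. In that case no normalization keeps these distances finite and the crossing distances positive.*

### 1.4 Geometric properties of the limit space

Let $\gamma_{\rm BRW}=\sigma\sqrt{2\log4}$. As in [KKT], the supercritical regime is defined by $\gamma_{\rm BRW}+\log\lambda>0$.

**Theorem 3.** *Let $\sigma<\sigma_*$. Almost surely the completion of $(V_\infty,D)$ is a length space, and in particular it is path connected. In the supercritical regime, every dyadic subsquare of $\Sigma$ almost surely has infinite diameter. This regime contains all $\sigma<\sigma_*$ larger than $(2-\sqrt2)\sqrt{\log 2}=0.487\ldots$*

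Since $\sigma_*>0.588$, Theorem 1 covers the transition and a non-empty supercritical phase.

## 2. Strategy of the proof

### 2.1 Lines and corners

For the free field, a circuit around an annulus costs about as much as a crossing of it. Here this fails, because the circuit may have to visit a very expensive side of a dyadic line. We use instead a *loop* that crosses each line at a carefully chosen point. Any path that meets the loop can be connected to its cheap part at a cost comparable to the length of that path. Corners, where two cheap squares touch diagonally, are controlled by a first moment estimate on nested sequences of loops.

### 2.2 The three steps

1. *Tightness.* If $G$ bounds the standard deviation of logarithmic distances, Talagrand's inequality gives $G^2\le CG$.
2. *Regularity at each single scale.* A resampling inequality shows that a geodesic puts little of its length on rare events, on small balls, or near dyadic lines.
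3. *Comparison of two depths.* We shadow a geodesic of depth $n$ by a path of depth $n'$. The ratio of their lengths can oscillate on only boundedly many scales. If the two metrics were not proportional, a local modification would force oscillations at every scale.

### 2.3 Borrowed ideas

The induction on the variance follows [DDDF, DG1], and Talagrand's inequality was brought to first passage percolation in [BKS]. Joining reflected paths goes back to [BB]. Comparing two metrics by forcing a geodesic through a prescribed pattern is the scheme of [GM, DG2], related to the modification argument of [vdBK]. The bound on oscillations is a form of coarse differentiation [EFW].

## 3. Open questions

We expect that $\sigma_*=\infty$, by analogy with the theorem of [DGS] for the free field, but we do not prove it. We also do not prove uniqueness among all solutions of (1.1), and we do not determine the topology at the critical point.

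## 4. Crossing estimates

From here to the end of Section 9 we assume $\chi>0$. Euclidean distances and diameters are taken in the sup norm. The index $n$ is called the *depth*. A *path* consists of whole edges, a *curve* may contain parts of edges, and $|P|$ denotes length. *Relative* lengths at level $k$ are computed after dividing each $W_S$ by the value at its ancestor of level $k$. Constants $c,C$ never depend on depths or levels.

A *problem* consists of a rectangle $U\subset[-2,3]^2$ made of squares of some level $k_0$, and two disjoint such squares $A,A'\subset U$. We multiply $W$ by $0$ on $A\cup A'$ and by $\infty$ outside $U$. Then $L=L_n$ is the distance between the centres of $A$ and $A'$, $\gamma$ is a measurably chosen simple geodesic, and $\mu$ is its length measure divided by $L$. The *weight* of a square $S$ of level $k$ is
$$w_S=a_{n-k}W_S .$$

### 4.1 Quantiles

Let $H_n$ be the length of the shortest lengthwise crossing inside $[0,3]\times[0,1]$. Fix a small $\varepsilon_0$. Let $e_n$ be the $\varepsilon_0$-quantile of $E_n$ and $h_n$ the $(1-\varepsilon_0)$-quantile of $H_n$, so that $e_n\le a_n\le h_n$. Let $M_j$ be the maximum of $|\log W_S|$ over the squares of level $j$ in $[-2,3]^2$. Then $\mathbf P(M_j>t)\le C4^je^{-t^2/2\sigma^2j}$.

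**Lemma 1.** *For $j\le n$, outside an event of probability $Ce^{-c2^j}$,*
$$E_n\ge e^{-M_j}e_{n-j},\qquad H_n\le C4^je^{M_j}h_{n-j}.$$

*Proof.* Each square of level $j$ carries a copy of $E_{n-j}$, in relative lengths, and each rectangle of three such squares carries a copy of $H_{n-j}$. Call a copy bad if it is below $e_{n-j}$, respectively above $h_{n-j}$. Bad copies form a finite-range percolation of density at most $\varepsilon_0$. The first inequality can fail only if there is a chain of $c2^j$ bad squares. The second can fail only if a chain of $c2^j$ bad rectangles blocks the crossing. The Peierls argument applies. ∎

Thus there is $j_0\ge4$ such that $e_n\ge C^{-j}e_{n-j}$ and $h_n\le C^jh_{n-j}$ for $j\ge j_0$.

**Lemma 2.** *There is $\chi_1>0$ such that $e_n\ge ce^{\chi_1j}e_{n-j}$ for $j_0\le j\le n$.*

*Proof.* Cut the optimal path for $E_n$ into curves of diameter $2^{-k-3}$. For each curve choose, among the squares of level $k$ that it meets, one with the least $W_S$. Consecutive chosen squares touch, so their sides contain a competitor for $E_k$. Hence $E_n\ge E_kY/2$, where $Y$ is the least relative length of a curve of that diameter.

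Apply Lemma 1, with $j=\lceil\sqrt k\rceil$, around all squares of level $k+5$. It gives $Y\ge e^{-o(k)}e_{n-k-5-j}$ with probability tending to one as $k\to\infty$, uniformly in $n$. Also $\log E_k$ is a $\sigma\sqrt k$-Lipschitz function of the Gaussian variables, so $E_k\ge e^{\chi k/2}$ with probability tending to one. For one large $k_1$ we obtain $e_n\ge e^{\chi k_1/4}e_{n-k_1}$ for all $n\geq k_1$. Now iterate. ∎

Consider the finitely many problems with $U=[-2,3]^2$ and $k_0=m_0$, where $m_0$ is chosen in the next proof. Fix $N$. Let $G$ be $1$ plus the largest standard deviation of $\log L_n$ for these problems and $n\le N$. Until the end of Section 6 all depths are at most $N$, and constants do not depend on $N$.

**Lemma 3.** *We have $h_n\le e^{CG}e_n$.*

*Proof.* The optimal path for $E_n$ joins two consecutive parallel lines of $\Gamma_0$. Hence one of our problems, with $A$ and $A'$ touching such lines, satisfies $\mathbf P(L_n\le e_n)\ge c(m_0)$. By Chebyshev's inequality, $L_n\le e^{CG}e_n$ with probability as close to one as we wish.

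Use this problem at depth $n-j_0$, on the grid $\Gamma_{j_0}$. Reflect it repeatedly in the lines touched by $A$ and $A'$. A bounded number of copies gives a chain of paths running along the middle of $[0,3]\times[0,1]$. Each gap in the chain is contained in two adjacent squares of level $j_0+m_0$, and we close it with a circuit around them.

The circuits involve a number of deterministic squares that does not depend on $m_0$. So their values $W_S$ are at most $e^{C\sqrt{m_0}}$ with high probability. By Lemma 1 with a fixed large $j=j_1$,
$$h_n\le e^{C(m_0)G}e_{n-j_0}+Ce^{C\sqrt{m_0}}\,h_{n-m},\qquad m=j_0+m_0+j_1 .$$
Divide by $e_n$ and use Lemma 2. For large $m_0$ this gives $h_n/e_n\le e^{CG}+\frac12h_{n-m}/e_{n-m}$, and the claim follows. ∎

These lemmas imply
$$e^{-CG-Cj}\le a_{n-j}/a_n\le e^{CG-\chi_1j}.\tag{4.1}$$
(For $j<j_0$, compare both depths with $n-j-j_0$.) Apply Lemma 1 with $j$ a small multiple of $u$, or the bound on $M_n$ if this exceeds $n$. We get
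$$\mathbf P(E_n<e^{-CG-u}a_n)+\mathbf P(H_n>e^{CG+u}a_n)\le Ce^{-cu}.\tag{4.2}$$

### 4.2 Meshes and points

Consider a rectangle made of squares of level $i<n$. Its *mesh of level $i$* is the union of the shortest lengthwise crossings inside each of its rows and columns. For $i\ge n$ the mesh consists of all its edges. A mesh is connected.

Let $V$ be a union of squares of level $k+j$, contained in a $7\times7$ block of level $k$. Let $Z_V(j)$ be the least $Z\ge1$ with the following properties, in relative terms at level $k$:

- every curve in the interior of $V$ of diameter $2^{-k-j}$ has length at least $a_{n-k}/Z$;
- every mesh of level at most $k+j$ in $V$ has length at most $Za_{n-k}$;
- the values of $W$ down to level $k+j$ lie in $[1/Z,Z]$.

Such curves cross annuli of level $k+j+2$, and meshes can be assembled from crossings of that level. If this level exceeds $n$ we use single edges. A union bound with (4.1) and (4.2) gives
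$$\mathbf P\big(Z_V(j)>e^{C(G+j)+u}\big)\le Ce^{-cu}.\tag{4.3}$$

**Lemma 4.** *Let $z,z'$ be deterministic vertices of $\Gamma_n$ in a square $S$. Their distance inside $S$ exceeds $e^{CG+u}w_S$ with probability at most $Ce^{-cu}$.*

*Proof.* Take nested squares $S=S_0\supset S_1\supset\cdots$ containing $z$, down to level $n$. Their meshes, each two levels finer than the square, form a connected set containing $z$. Its length is at most $\sum_iZ_{S_i}(2)w_{S_i}$. By (4.1), (4.3) and the Gaussian tail, the $i$-th term exceeds $e^{CG+u-\chi_1i/3}w_S$ with probability at most $Ce^{-c(u+i)}$. Do the same for $z'$. ∎

We will apply this lemma to the *first-hit point* of a union of squares, that is, the end of a shortest path stopped upon reaching it. This point does not depend on the variables inside the squares.

## 5. Loops and rays

### 5.1 Loops

Fix a problem and two depths $n,n'$, possibly equal. Weights refer to depth $n$ unless they carry a prime. A *cell* of level $j$, where $k_0+3\le j\le n\wedge n'-10$, is a vertex $v\in U$ of $\Gamma_j$ together with the squares
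$$Q_v=v+2^{-j}[-1,1]^2,\qquad I_v=v+2^{-j}[-\tfrac34,\tfrac34]^2 .$$
Its *quadrants* are the squares of level $j$ in $U\cap Q_v$. For two quadrants sharing a side, take the larger weight, and let $y_v$ be the minimum of this over all such pairs. At a corner of $U$, let $y_v$ be the weight of the only quadrant. If $Q_v$ contains an endpoint of $\gamma$, all its weights vanish, and the estimates below are trivial for it.

Put $\rho_j=\max_{j\le i\le n\wedge n'}a_{n'-i}/a_{n-i}$. A path is *long* for $v$ if its diameter is at least $2^{-j-6}$.

**Lemma 5.** *There are a variable $X_v\ge1$, an outer loop in $\Gamma_n$ and an inner loop in $\Gamma_{n'}$. They depend only on the $g_S$ of level greater than $j$ for which $S$ overlaps $Q_v\setminus I_v$, and*
$$\mathbf P(X_v>e^{CG+u})\le Ce^{-cu}.$$
*The loops lie in disjoint concentric rings, and each separates $I_v$ from $\partial Q_v$ in $U$. For arbitrary weights of the quadrants, the following hold.*

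1. *The outer loop has length at most $X_v$ times the largest weight. A long path of $\Gamma_n$ meeting a loop has length at least $1/X_v$ times the smallest weight.*
2. *The inner loop contains increasing connected sets $N_v(t)$, $t\ge0$, with $|N_v(0)|\le X_v\rho_jy_v$ and $|N_v(t)\setminus N_v(0)|\le X_vt$. The set $N_v(0)$ joins two perpendicular half-axes at $v$ through a quadrant of weight at most $y_v$.*
3. *If a long path of $\Gamma_{n'}$ of length at most $t$ meets the inner loop at $z$, then $z\in N_v(t)$. If a long path of $\Gamma_n$ of length at most $t/\rho_j$ does so, then $z$ lies on an edge of the loop with an endpoint in $N_v(t)$.*
4. *Statements 2 and 3 hold for the outer loop, with $n'=n$ and $\rho_j=1$.*

*Proof.* Rescale $Q_v$ to $[-1,1]^2$ and fix an integer $M\ge CG$.

*Blocks.* A *block* is a pair of squares with a common side, its base, on an axis. Its two *children* are the blocks $M$ levels finer whose bases lie on either side of the midpoint of its base. A descent from child to child stops, for depth $n$, at the first block whose level $i$ satisfies $i+M+2>n$. This block is *terminal*.

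Identify a square $R$ of a block of level $i$ with $[0,1]^2$, base at the bottom. The *piece* of $R$ is the mesh of level $i+M+2$ of $[\frac14,\frac34]\times[2^{-M-1},\frac34]$. In a terminal block, the piece consists instead of all edges in $[\frac14,\frac34]\times[0,\frac34]$ not lying on the axis. A piece meets the pieces of the children on its side. The two pieces of a terminal block have the same vertices on the axis.

Let $K_0=e^{C_1M}$. A block is *good* if, in relative terms, each of its squares $R$ satisfies the following at each depth for which the descent has not already stopped:

- $Z_R(M+3)\le K_0$;
- the midpoint of the base is joined to the piece, inside $R$, at cost at most $K_0w_R$;
- unless the block is terminal, the squares of the children on this side have weight at most $w_R/2$.

By (4.1), (4.3) and Lemma 4, a block fails to be good with probability $\epsilon\le Ce^{-cM}$. The probability $q$ that no descent from a block is entirely good satisfies $q\le\epsilon+q_1^2$, where $q_1$ is the same probability for a child. By induction $q\le2\epsilon$.

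*The loops.* Take $r=25/32$ for the inner loop and $r=29/32$ for the outer one. On each half-axis start a good descent from the block with base $[r,r+\frac1{32}]$. The *arm* of the first quadrant is the union of the meshes of level $j+7$ of $[r,r+\frac1{32}]\times[\frac1{64},r+\frac1{32}]$ and of its mirror image in the diagonal. The other quadrants are treated symmetrically.

The *arc* of a quadrant is its arm together with the pieces of its two descents. The loop is the union of the arcs. A *tail* is the union of the pieces on one side of a descent, from some square $R$ on. Its length is at most $2K_0w_R$, in the weights of its depth.

Choose the least $M$ for which the eight descents exist and $Z_{Q_v\setminus I_v}(7)\le K_0$ at both depths. Put $X_v=K_0^C$. This gives the tail bound and statement 1.

*The sets $N_v(t)$.* Take the arcs of the quadrants with $w'\le\max(y'_v,K_0t)$. They include a pair sharing a side whenever there is one, so their union is connected. Add every tail that starts at a square with $w'_R\le K_0t$ and is attached to this union on an axis. This defines $N_v(t)$ for $t>0$. For $t=0$ we use the same rule, and statement 2 follows.

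Let $P$ be a path as in statement 3. If $z$ is on an arm, then $P$ contains a curve of diameter $2^{-7}$ inside that quadrant. So the quadrant has $w'\le K_0t$, and $z\in N_v(t)$. If $z$ is on a piece, such a curve meets only two quadrants, so the arc of the cheaper one lies in $N_v(t)$. One of two things then happens.

- $P$ contains, in the interior of a square $R$ of the descent, a curve of diameter $2^{-M-3}$ times the side of $R$. Here $R$ is used at both relevant depths, and $z$ belongs to its tail. Then $w'_R\le K_0t$, and this tail lies in $N_v(t)$.
- $z$ lies on the axis, or within half an edge of it in a terminal piece. Then the adjacent vertex on the axis belongs to the cheaper arc. If $P$ is a path of $\Gamma_{n'}$, this vertex is $z$.

To see that these cases are exhaustive, only the situation where $P$ has the smaller depth needs a comment. If $z$ is off the axis, and at or beyond the block that is terminal for that smaller depth, take $R$ in this block. The whole edge of $P$ through $z$ supplies the required curve. ∎

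### 5.2 Rays

Fix an integer $s\ge4$. A *ray* is a sequence of cells $v_0,\dots,v_\ell$ of levels $j+is$ with
$$|v_i-v_{i-1}|\le\tfrac58\,2^{-j-(i-1)s}.$$
Then $Q_{v_i}\subset I_{v_{i-1}}$. The vertices nearest to a point $x$ form *the ray of $x$*.

Let $u$ be a cell of level $j'$. It is *old* if it is a vertex of $\Gamma_{j'-s}$, and *new* otherwise. Along a ray, old means $v_i=v_{i-1}$. For each of the four squares of level $j'$ at $u$, take the ratio of its weight to that of its ancestor $s$ levels up, ignoring the multipliers $0$ and $\infty$. Let $Y_u^+$ and $Y_u^-$ be the largest and smallest ratios. Put $\kappa_u=\exp(2\sigma\max|g_S|)$, where $S\subset Q_u$ has level $j'$ or $j'+1$.

Call $u$ *regular* if it is new and $X_u$, $\kappa_u$, $Y_u^+/Y_u^-$ are all at most $K$. At a new cell, every quadrant has a neighbour with the same ancestor $s$ levels up. So $y_u$ is at most $Y^+_u/Y^-_u$ times the smallest weight. Set
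$$\varphi_u=\max\Big(1-\frac1{1+X_u},\,2Y^+_u\Big)\ \text{ if $u$ is old},\qquad\varphi_u=1+X_u\frac{Y_u^+}{Y_u^-}\ \text{ if $u$ is new}.$$

The *inner variables* of a cell $v$ of level $j$ are the $g_S$ with $S\subset I_v$ of level at least $j+2$. They do not affect the regularity of $v$ or its loops. For a ray from $v=v_0$, let $\varphi^*$ be $1+2Y^+_{v_1}+X_{v_1}Y^+_{v_1}/Y^-_{v_1}$, computed without the factors of level $j+1$. Then $\varphi_{v_1}\le\kappa_v\varphi^*$.

Let $\nu$ be the number of regular cells among $v_2,\dots,v_\ell$. Let $i^*$ be the last index $i\ge2$ with $X_{v_i}\le K$, and put
$$\Lambda=\varphi^*\varphi_{v_2}\cdots\varphi_{v_{i^*-1}}(1+\varphi_{v_{i^*}}).$$
If there is no such index, put $\Lambda=1$. Both $\nu$ and $\Lambda$ are functions of the inner variables of $v$.

**Lemma 6.** *One can choose a constant $\theta\in(0,1)$, an integer $s\le CG$, and numbers $K,1/z,1/\eta_0\in(1,e^{CG}]$ so that*
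$$\mathbf E\sum_{\text{rays }v_0,\dots,v_\ell\text{ from }v}z^\nu\Lambda^\theta\le e^{CG}(1-\eta_0)^\ell .$$

*Proof.* Fix the value of $i^*$. The summand is a product of one factor for each step. The factor is $z^{\mathbf 1\{\text{regular}\}}\varphi^\theta$ for the steps from $2$ to $i^*-1$, and $\mathbf 1\{X>K\}$ after $i^*$. Factors whose indices have the same parity depend on disjoint variables. By Cauchy–Schwarz, the expectation is at most the product of their $L^2$ norms. It remains to sum these norms over the at most $C4^s$ choices at each step.

Take $\theta$ small enough that $\mathbf EX^{8\theta}\le e^{CG}$ and $\mathbf E(Y^+)^{2\theta}\le e^{CG-cs}$. The old choice has
$$\mathbf E\varphi^{2\theta}\le1-e^{-CG}+e^{CG-cs},$$
which is at most $1-e^{-C'G}$ for a suitable $s\le CG$. The new choices contribute in total at most $e^{CG}(z+K^{-c})$. The factors $\mathbf 1\{X>K\}$ contribute at most $e^{CG}K^{-c}$. With $K$ and $1/z$ equal to large powers of $e^G$, each step therefore contributes at most $1-e^{-CG}$. The steps $1$ and $i^*$ contribute at most $e^{CG}$. Finally sum over $i^*$. ∎

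Define
$$\Xi_\ell(v)=\sum_{\text{rays with }\nu=0}\Lambda^\theta,\qquad\Theta_\ell(v)=\max_{\text{rays}}\min\big(2K^3/\nu,\;K\Lambda\big),$$
where $K\Lambda$ is read as $\infty$ if $i^*$ does not exist. By Lemma 6 and Markov's inequality,
$$\mathbf E\,\Xi_\ell\le e^{CG}(1-\eta_0)^\ell,\qquad\mathbf P(\Theta_\ell>e^{CG}/\ell)\le e^{CG}/\ell.\tag{5.1}$$

**Lemma 7.** *Suppose that $\gamma$ visits $I_{v_\ell}$. Let $T_i$ be its length between its first and last visits to $I_{v_i}$, where $T_0$ may be replaced by any larger number. Then*
$$T_{i^*-1}+y_{v_{i^*}}\le\kappa_{v_0}\Lambda\,(T_0+y_{v_0}),\qquad T_\ell\le\kappa_{v_0}\Theta_\ell(v_0)\,(T_0+y_{v_0}),$$
*the first inequality holding whenever $i^*$ exists.*

*Proof.* Put $\Delta_i=T_{i-1}-T_i$. Join the first and last points of $\gamma$ on the outer loop of $v_i$. Lemma 5 and the minimality of $\gamma$ give
$$T_i\le X_{v_i}(\Delta_i+y_{v_i}).\tag{5.2}$$
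If $v_i$ is new, then $y_{v_i}\le X_{v_i}\Delta_iY^+_{v_i}/Y^-_{v_i}$. If it is old, then $y_{v_i}\le Y^+_{v_i}y_{v_{i-1}}$. In both cases
$$T_i+y_{v_i}\le\varphi_{v_i}(T_{i-1}+y_{v_{i-1}}),$$
which gives the first inequality.

The right side of (5.2) is at most $2K^3\Delta_i$ at a regular cell, and some regular cell has $\Delta_i\le T_0/\nu$. At $i=i^*$ it is at most $K(T_{i^*-1}+y_{v_{i^*}})$. This gives the second inequality. ∎

## 6. Tightness

We use the Gaussian form of Talagrand's inequality ([T], [Ch, Theorem 5.1]). For a Lipschitz function $F$ of finitely many independent standard Gaussian variables,
$$\operatorname{Var}F\le C\sum_i\frac{\|\partial_iF\|_2^2}{1+\log(\|\partial_iF\|_2/\|\partial_iF\|_1)} .$$

**Proposition 8.** *$G$ is bounded independently of $N$.*

*Proof.* Take one of the problems defining $G$, and $F=\log L_n$. Almost everywhere $\partial_SF=\sigma\mu_S$, where $0\le\mu_S\le\mu(S)$ and the $\mu_S$ sum to $1$ at each level. In particular, each level contributes at most $C$.

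Let $S$ have level $k$. It lies in $I_v$ for a cell $v$ of level $k-10$, and $|\gamma\cap S|$ is at most the length of the outer loop of $v$. The weights of the quadrants are at most $e^{CG-\chi_1k}a_n$ times log-normal variables of logarithmic variance at most $\sigma^2k$. Moreover (4.3) bounds $L/a_n$ from below. Hence $\mathbf E\mu_S\le e^{-ck}$ for $k\ge CG$.

Next apply Lemma 7 to the rays starting at level $k_0+3$, with $T_0=L$. By (4.3) and (5.1),
$$\mathbf E\max_{S\text{ of level }k}\mu(S)\le e^{CG}k^{-c}.\tag{6.1}$$

Let $k\ge CG$. The squares with $\|\mu_S\|_2\le e^{ck/4}\|\mu_S\|_1$ contribute at most $Ce^{-ck/2}$ in total. The others contribute at most $Ck^{-1}\mathbf E\max_S\mu(S)$. Thus
$$\operatorname{Var}F\le CG+C\sum_k k^{-1}\min(1,e^{CG}k^{-c})\le CG .$$
Since $G$ is finite, $(G-1)^2\le CG$ bounds it. ∎

From now on $G,s,K$ are constants. By (4.3), $\log(L_n/a_n)$ has uniformly exponential tails for every problem.

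**Lemma 9 (joining).** *Given $r_1,\eta,\varepsilon>0$, there is $r>0$ with the following property. Let $S\subset U$ be a square of level $k\geq k_0$, other than a subsquare of $A$ or $A'$, with $n-k$ large, and measure Euclidean distances in units of its side. The next statement holds on an event of probability at least $1-\varepsilon$ that is determined by the variables strictly below $S$.*

*Suppose $z\in S$ is at distance at least $r_1$ from $\partial S$. Suppose two paths start at distance at least $r_1$ from $z$ and end within $r$ of $z$. Then their starting points are joined by a path whose length is at most the sum of their lengths plus $\eta w_S$.*

*Proof.* Follow the ray of $z$ from a cell $v_0$ of size comparable to $r_1/8$. Stop both paths when they enter $I_{v_\ell}$. Let $T_i$ be their total length after first entering $I_{v_i}$.

If $T_0$ exceeds the length of the outer loop of $v_0$, join the paths through this loop at no extra cost. If (5.2) fails for some $i$, join them through the loop of $v_i$, again at no extra cost. Otherwise the proof of Lemma 7 applies. It gives a connection of cost at most $\kappa_{v_0}\Theta_\ell(v_0)(T_0+y_{v_0})$, where $(T_0+y_{v_0})/w_S$ is bounded by a tight variable. Take $\ell$ large and use (5.1) for the finitely many possible $v_0$. ∎

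## 7. The length measure of a geodesic

Fix a problem. The cells of *generation* $i$ are those of level $j_i=k_0+3+is$. Only cells of generation at least $1$ are called regular. Suppose that $v$ is regular and that $\gamma$ visits $I_v$. Let $T_v$ be the length of $\gamma$ between its first and last points on the outer loop. By Lemma 5, $y_v\le CT_v$, and these two points are joined on the loop at cost at most $C_1T_v$. For all other cells put $T_v=0$.

### 7.1 The resampling inequality

**Lemma 10.** *Let $\Xi_v\ge0$ be a function of the inner variables of $v$. Summing over the cells of one generation,*
$$\mathbf E\sum_v\frac{T_v}L\,\Xi_v\le C\max_v\mathbf E\,\Xi_v .$$

*Proof.* Fix $v$. Resample its inner variables, and then multiply the weights of its quadrants by $e^{-t}$. Let $\tilde L_t$ be the new distance, and $\tilde m_t$ the length in $Q_v$ of the new geodesic.

Assume $T_v>0$. Rerouting $\gamma$ through the loop gives
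$$\tilde L_t\le L-T_v+C_1e^{-t}T_v .$$
Conversely, $L\le\tilde L_0+C\tilde m_0$. Indeed, either the new geodesic avoids $I_v$, or we reroute it through the same loop.

Since $-\partial_t\tilde L_t\le\tilde m_t$, the choice $t_0=\log2C_1$ gives
$$T_v/2\le C\tilde m_0+\int_0^{t_0}\tilde m_t\,dt,\qquad\tilde L_t\le CL .$$
The variables $\tilde m_t/\tilde L_t$ and the regularity of $v$ are independent of $\Xi_v$. On a regular cell the shifted Gaussian variables are bounded, so the shift changes their density by a bounded factor. Hence
$$\mathbf E[T_v\Xi_v/L]\le C\,\mathbf E\,\Xi_v\cdot\mathbf E\mu(Q_v).$$
Finally, $\sum_v\mu(Q_v)\le9$. ∎

Given $i$ and $\ell_0$, call a point *late* if its ray has no regular cell in the generations from $i-\ell_0$ to $i$. For a cell $u$, let $T^-_u$ be the length of $\gamma$ from its first to its last edge that meets the inner loop or the region enclosed by it.

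**Lemma 11.** *For every $\varepsilon>0$ there is $\ell_0$ such that, for large $i$, the following holds with probability at least $1-\varepsilon$. There is a family $\mathcal X$ of cells with $X_u\le K$ and*
$$\sum_{u\in\mathcal X}(T^-_u+y_u)\le\varepsilon L .$$
*It contains a cell on the ray of every late point for which $\gamma$ visits $I_{v_i}$.*

*Proof.* Let $v$ be the last regular cell on the ray of such a point, $\ell>\ell_0$ generations before the end. Consider the ray from $v$. If $\Lambda<1$, put $u=v_{i^*}$ in $\mathcal X$. Otherwise put $u=v$.

By Lemma 7, in both cases $T^-_u+y_u\le CT_v\Lambda^\theta$. By Lemma 10 and (5.1), the sum of these terms divided by $L$ has expectation at most $C\sum_{\ell>\ell_0}e^{-c\ell}$.

It remains to treat rays with no regular cell. With probability tending to one, $\Xi_i(v)\le e^{-ci}$ for all $v$ of generation $0$. Then $\Lambda<1$ on all these rays, and we use $v_{i^*}$. By Lemma 7 with $T_0=L$, their total contribution divided by $L$ tends to zero in probability. ∎

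### 7.2 Three regularity properties

**Proposition 12.** *For every $\eta>0$ there are $\varepsilon,\delta>0$ and $\ell$ such that the following hold whenever $k$ and $n-k$ are large. Below, $S$ runs over the squares of level $k$.*

(a) *Suppose $\mathcal E_S$ has probability at most $\varepsilon$ and depends only on variables of level greater than $k$ in the $3\times3$ block around $S$. Then the union of the squares where $\mathcal E_S$ occurs has expected $\mu$-measure at most $\eta$.*

(b) *$\mathbf E\sum_S\max_{S'}\mu(S')\le\eta$, where $S'\subset S$ has level $k+\ell$.*

(c) *The $\delta2^{-k}$-neighbourhood of $\Gamma_k$ has expected $\mu$-measure at most $\eta$.*

*Proof.* Take $n'=n$. For (a) and (b), let $i$ be the last generation with $j_i\le k-10$. Choose $\ell_0$ so that the family $\mathcal X$ of Lemma 11 covers a small expected mass. Every remaining point has a regular cell $v$ on its ray in one of $\ell_0+1$ given generations, and $\mu(I_v)\le T_v/L$.

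For (a), apply Lemma 10 with $\Xi_v$ equal to the number of events $\mathcal E_S$ that occur among the squares whose block lies in $I_v$. Its expectation is at most $C(\ell_0)\varepsilon$.

For (b), Lemma 7 gives $\mu(S')\le C\min(1,\Theta_{\ell'}(v))T_v/L$, where $\ell'\to\infty$ as $\ell\to\infty$. Each $v$ serves at most $C(\ell_0)$ squares $S$. Apply Lemma 10 and (5.1).

For (c), let $v$ be a regular cell of level $j$ with $T_v>0$. Let $O_v$ be the union of the squares of level $j+q$ in $Q_v$ that do not touch $\Gamma_j$. Join the first and last points of $\gamma$ on the outer loop, using arcs of weight at most $CT_v$ and the two tails met by $\gamma$. Weights halve along a tail, so the part of this connection not interior to $O_v$ has length at most
$$C2^{-cq}T_v+C\max|\gamma\cap S'| ,$$
where $S'\subset Q_v$ has level $j+\lfloor q/2\rfloor$. The second term accounts for a tail that starts below this level.

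Multiply the weights in $O_v$ by $e^{-t}$, and let $\mu_t$ be the resulting measure. As in Lemma 10, for large $q$,
$$\mu(I_v)\le C\int_0^{t_0}\mu_t(O_v)\,dt+C\max\mu(S').$$
Given $\eta'>0$, choose $q$ by (b) so that the last terms have expected sum at most $\eta'$. By (a), we may discard at the same cost the cells where a Gaussian variable of level $j+q$ is very large. The shift then has bounded density. For any deterministic set $\mathcal V$ of cells of level $j$ we obtain
$$\mathbf E\sum_{v\in\mathcal V\text{ regular}}\mu(I_v)\le C\eta'+C(\eta')\,\mathbf E\sum_{v\in\mathcal V}\mu(O_v).\tag{7.1}$$

For $j\ge k$, let $\mathcal V$ be the set of cells centred on $\Gamma_k$. The sets $O_v$ lie at distance between $2^{-j-q}$ and $2^{-j}$ from $\Gamma_k$. So the last expectation in (7.1), summed over all $j$, is at most $Cq$. Among $J$ consecutive windows of $\ell_0+1$ generations, one therefore has sum at most $Cq/J$.

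If $\delta$ is small, the ray of a point within $\delta2^{-k}$ of $\Gamma_k$ stays on $\Gamma_k$ throughout these windows. Such a point is either late for the chosen window or is counted in (7.1). Choose $\ell_0$, then $\eta'$, then $J$, and finally $\delta$. ∎

## 8. Comparison of two depths

### 8.1 Shadowing a geodesic

**Proposition 13.** *For every $\varepsilon>0$ there is $\ell_0$ such that the following holds with probability at least $1-\varepsilon$, for large $i$ with $j_i\le n\wedge n'-10$.*

*There are subpaths $J_1,\dots,J_r$ covering $\gamma$ in order, with each edge in at most four of them. There is also a path $\Pi=\Pi_1\cdots\Pi_r$ of $\Gamma_{n'}$ from $A$ to $A'$, with $\Pi_l$ within $C\operatorname{diam}J_l$ of $J_l$. Each index is of one of two kinds.*

- *Ordinary: $J_l$ lies in a cell of level at least $j=j_i-s\ell_0$, and $|\Pi_l|\le C\rho_j|J_l|$.*
- *Exceptional: $|J_l|\le b_l$ and $|\Pi_l|\le C\rho_0b_l$, where $\sum b_l\le\varepsilon L$.*

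*The constant $C$ does not depend on $\varepsilon$.*

*Proof.* To a point of $\gamma$ that is not late, attach the last regular cell of its ray up to generation $i$. To a late point attach a cell of $\mathcal X$ from Lemma 11. These cells give the ordinary and exceptional indices respectively, and all have $X_u\le K$.

Let $\Omega_u$ be the component of $U$ minus the inner loop that contains $I_u\cap U$. Each point of $\gamma$ lies in an open excursion of $\gamma$ in the set $\Omega_u$ attached to it. Extract a minimal cover by such excursions and order it. Consecutive excursions overlap, and the others are disjoint.

If an exceptional cell occurs more than once, merge everything from its first to its last occurrence into one interval. Finally extend all intervals to whole edges. This defines the $J_l$. For an exceptional cell put $b_l=T^-_u+y_u$.

For the cell $u$ of $J_l$, of level $j'$, take the net $N_l=N_u(\rho_{j'}|J_l|)$. By Lemma 5 it satisfies the length bound claimed for $\Pi_l$. It contains an endpoint of the edge of the loop at each end of the excursion.

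Consider two consecutive cells, and let $u$ be at least as large as the other one, $u'$. If $u=u'$, the nets meet. Otherwise one end of the excursion of $u$ lies in $\Omega_{u'}$, so the net of $u$ contains a point of $\overline{\Omega_{u'}}$. This net is not contained in $\Omega_{u'}$, because it joins two perpendicular half-axes at $u$. Hence it meets the inner loop of $u'$.

By Lemma 5, the meeting point is linked to $N_{u'}(0)$ at a cost of at most $K$ times the length of the net of $u$. Assign this link to the index of $u$. The nets and links form a connected chain from $A$ to $A'$, and it contains the required path. ∎

**Corollary 14.** *We have $c\lambda^{-n}\le a_n\le C\lambda^{-n}$.*

*Proof.* Fix $m$. Let $r_p$ be either $a_{p+m}/a_p$ for all $p$, or its inverse for all $p$, and put $\beta_p=\max_{p'\le p}r_{p'}$. Apply Proposition 13 to the depths $p$ and $p+m$, in the corresponding order, with the last available generation.

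Since $\log(L_n/a_n)$ is tight, a small enough $\varepsilon$ gives
$$r_p\le C\beta_{p_1}+\tfrac12\beta_p\qquad(p\ge p_1),$$
with $C$ and $p_1$ independent of $m$. So $\beta_p\le C\beta_{p_1}\le Cr_0$ by (4.1). Thus $c\,a_pa_m\le a_{p+m}\le Ca_pa_m$, and Fekete's lemma gives the claim. ∎

From now on, lengths at depth $n$ are multiplied by $\lambda^n$, and $w_S=\lambda^kW_S$ at level $k$. All the $\rho_j$ become bounded.

For a point $t$ of $\gamma$, let $l(t)$ be the first index with $t\in J_l$, and let $\pi(t)$ be the starting point of $\Pi_{l(t)}$. Let $f(t,t')$ be the distance at depth $n'$ between $\pi(t)$ and $\pi(t')$. Let $\langle t,t'\rangle\ge f(t,t')$ be the length of $\Pi$ between these two points. Then
$$\langle t,t'\rangle\le C|\gamma[t,t']|+C\sum_{\substack{l\text{ ordinary}\\ J_l\ni t}}|J_l|+C\sum_{\substack{l\text{ exceptional}\\ l(t)\le l<l(t')}}b_l.\tag{8.1}$$
Unless stated otherwise, we use the last available generation.

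### 8.2 Patterns

Write $S^\delta$ for the square obtained from $S$ by removing a margin of $\delta$ times its side. Fix *data* $(\delta,r,K_1,\varepsilon)$, with $\delta$ dyadic and $r<\delta/4$.

An *$(n,n')$-pattern of ratio $\tau$* is a path of $\Gamma_n$ in $\Sigma^\delta$, with ends $u,v\in\partial\Sigma^\delta$ and length $\ell\in[1/K_1,K_1]$, that has the following property. Every path of $\Gamma_{n'}$ in the interior of $\Sigma$ from the ball $B(u,r)$ to the ball $B(v,r)$ has length at least $\tau\ell$.

Let $\tau(n,n')$ be the supremum of the ratios for which such a pattern exists with probability at least $\varepsilon$, or $0$ if there are none. By (4.3), it is bounded in terms of the data for large depths. Patterns in other squares are defined by scaling.

**Proposition 15.** *For every problem and every $\eta>0$, there are data such that, for all large $n,n',k$,*
$$\mathbf P\big(L_{n'+k}\le(\tau(n,n')+\eta)L_{n+k}\big)\ge1-\eta .$$

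*Proof.* Let $\gamma$ have depth $n+k$, and put $\tau=\tau(n,n')+\eta/2$. Fix $\eta'\ll\eta$. By Proposition 12(c), choose $\delta$ so that the squares $S^{2\delta}$ of level $k$ carry all but $\eta'$ of the expected mass. A *passage* is a maximal subpath of $\gamma$ in $S^\delta$ that meets $S^{2\delta}$. Euclidean distances are in units of $2^{-k}$.

Let $\varepsilon$ be given by Proposition 12(a) for $\eta'$. Losing expected mass $C\eta'$, we keep only the squares $S$ with the following properties. The constants are chosen in the order shown.

1. Curves of diameter $\delta$ in $S$ have length at least $w_S/K_1$, and $S^\delta$ is surrounded by a circuit of length at most $K_1w_S$. So there are at most $K_1^2$ passages, each of length between $w_S/K_1$ and $K_1w_S$.
2. The two ends of each passage are at least $r_0$ apart. This follows from Lemma 9 and the minimality of $\gamma$. We then choose $r_1\ll r_0\wedge\delta$ by Proposition 12(b), so that the largest masses of balls of radius $r_1$, one in each square, have expected sum at most $\eta'/K_1^2$.
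3. Lemma 9 holds at depth $n'+k$, with parameters $r_1/2$ and $r$ and with error $\eta'w_S/K_1$.
4. There is no pattern of ratio $\tau$.
5. Curves of diameter $r/C$ in $S$ have length at least $w_S/K_2$, for a large constant $C$.

Let a passage run from $t$ to $t'$. Extend it backwards to $t^-$ and forwards to $t'^+$, each time until $\gamma$ first reaches distance $r_1$ from the corresponding end. Call the two extensions *windows*.

Discard $S$ if, for some passage, $\pi$ displaces one of these four points by more than $r$. For large depths the responsible interval $J_l$ is exceptional. By property 5 it has length at least $w_S/K_2$ in $S$. The passages discarded in this way have total length at most $CK_1K_2\sum b_l$.

For a remaining passage, property 4 gives a path of depth $n'+k$ and length at most $\tau|\gamma[t,t']|$ between the $r$-balls around its ends. Cut this path at a point far from both ends. Use property 3 to join its two halves to the parts of $\Pi$ over the windows. We get
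$$f(t,t')\le(\tau+2\eta')|\gamma[t,t']|+2\langle t^-,t\rangle+2\langle t',t'^+\rangle .$$

Sum this over the passages, and bound the gaps between them by (8.1). The gaps consist of discarded mass. The windows and the ordinary boundary terms in (8.1) contribute at most $CK_1^2$ times the masses of the balls in property 2. The exceptional terms contribute at most $C(K_1,K_2)\sum b_l$, which we make small by choosing the parameter of Proposition 13 last.

By Markov's inequality, $L_{n'+k}\le(\tau+C\sqrt{\eta'})L_{n+k}$ with probability at least $1-C\sqrt{\eta'}$. ∎

### 8.3 Opposite patterns cannot persist

**Proposition 16.** *Given data and $\eta>0$, there is $n_2$ with the following property. For all large $n_1$ and all $m\ge1$, some $n\in[n_1,n_1+n_2]$ satisfies*
$$\tau(n,n+m)\,\tau(n+m,n)\le1+\eta .$$

*Proof.* Suppose that this fails. Fix a problem and a large $k_1$, and take the depths $N=n_1+n_2+k_1+4$ and $N'=N+m$. For each $k\in[k_1,k_1+n_2]$, a square of level $k+4$ contains an $(n,n+m)$-pattern of ratio $\tau_1$ with probability at least $\varepsilon$, where $n=N-k-4$. The same holds for an $(n+m,n)$-pattern of ratio $\tau_2$. Here $\tau_1\tau_2>1+\eta$, and both ratios lie in a fixed compact subset of $(0,\infty)$.

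We will force $\gamma$ through the two patterns in turn. Constants below do not depend on $n_1,n_2,m,k$. Within a square $S$ of level $k$, we use its side and $w=w_S$ as units.

*Step 1: squares that the geodesic needs.* Choose a dyadic $\delta_0\le1/8$ so that the squares $S^{2\delta_0}$ carry expected mass at least $3/4$. Put $V=S^{\delta_0}$, and let $\mathcal F$ be generated by the variables of the squares not contained in $V$.

For $q\in\partial V$, let $\alpha(q)$ be the least length of a path from the centre of $A$ that meets $V$ only at its endpoint $q$. Define $\beta(q)$ in the same way from $A'$. Let $\alpha,\beta$ be their minima, attained at $x',y'$. All these are $\mathcal F$-measurable. So is the following event $\mathcal U$:

> Every path from $A$ to $A'$ avoiding $V$ has length at least $\alpha+\beta+\vartheta w$, and $\alpha(q)+\beta(q')\ge\alpha+\beta+\vartheta w$ whenever $|q-q'|\le r_1$.

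By Proposition 12(a), we can choose $\vartheta$ and then $r_1$ so that most of the mass is in squares with three properties. The square $V$ is surrounded by a circuit of length at most $Cw$. Curves of diameter $\delta_0$ have length at least $2\vartheta w$. Lemma 9 holds with error $\vartheta w$ for ends within $r_1$ of each other on $\partial V$.

If $\gamma$ visits $S^{2\delta_0}$ in such a square, then $L\ge\alpha+\beta+2\vartheta w$, and therefore $\mathcal U$ holds. Also $|\gamma\cap V|\le Cw$. Consequently
$$\mathbf E\sum_S\mathbf 1_{\mathcal U}\,\frac w{\alpha+\beta+w}\ge c.\tag{8.2}$$

*Step 2: the corridor.* Fix two separated squares $S_1,S_2$ of level $k+4$ in the middle of $S$. With probability at least $p>0$, independently of $\mathcal F$, they contain the first and the second pattern respectively, with ends $u_i,v_i$ in prescribed very small squares. Let $\ell_1,\ell_2$ be the lengths of the patterns. In this step and the next, the radius $r$ is scaled to $S_i$.

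On $\mathcal U$ we have $|x'-y'|>r_1$. Choose a chain of five sets $H_0,R_1,H_1,R_2,H_2$ in $V$, made of dyadic squares, in which only consecutive sets meet:

- $R_i$ is a slight enlargement of $S_i^\delta$.
- $H_0,H_1,H_2$ are thin tubes from $x'$ to $u_1$, from $v_1$ to $u_2$, and from $v_2$ to $y'$. Each has a long straight portion.
- A tube contains the ball of radius $r/10$ about each pattern end that it reaches. It meets the corresponding $R_i$ only within $r/2$ of that end.
- The tubes meet $\partial V$ only within $r_1/4$ of $x'$ and $y'$.

A finite list of corridors suffices. Choose $q'$ so that $r_3=2^{-q'}$ is much smaller than all their widths and gaps. Multiply the weights of level $k+q'$ by $\varepsilon_2$ in the tubes, and by $\varepsilon_1$ in the rest of $R_1\cup R_2$. Here $\varepsilon_2\ll\varepsilon_1\ll1$ are chosen last. Let $M_i$ and $M_i'$ be connected unions of meshes of level $k+q'+8$ filling $H_i$, at the two depths.

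We require two more events, with a large constant $K_2$ independent of $\varepsilon_1,\varepsilon_2$.

- (G1) Before the modification, $Z_S(q'+20)\le K_2$ at both depths, and $X_v\le K_2$ for all cells of level $k+q'+4$ in $S$.
- (G2) After the modification, the first-hit points of each $H_i$ from $A$ and from $A'$ are joined to $M_i$ at cost at most $K_2\varepsilon_2w$.

The probability that (G1) holds and (G2) fails is at most $p/4$ given $\mathcal F$, by Lemma 4, if the constant in (G2)is taken large in terms of the one in (G1). We keep the name $K_2$ for the larger constant.

The event that (G1) has conditional failure probability above $p/4$ depends only on variables below $S$. Its probability is as small as we wish. By Proposition 12(a) we may exclude it in Step 1, so (8.2) holds with its complement added to $\mathcal U$. On this smaller $\mathcal U$, the patterns, (G1) and (G2) occur together with conditional probability at least $p/2$.

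*Step 3: the new geodesic.* Work in the modified environment. The meshes and (G2) give $L\le\alpha+\beta+O(\varepsilon_1)$. By $\mathcal U$, the geodesic meets $V$, and its first and last points in $V$ are more than $r_1$ apart. Its length between them is $O(\varepsilon_1)$.

By (G1), a path of length $O(\varepsilon_1)$ starting in $V$ and of diameter larger than $2r_3$ stays within $r_3$ of the corridor. So $\gamma$ travels the whole corridor, in one direction or the other, without leaving the interior of $S$. In the straight portion of each $H_i$, choose a point $t_i\in H_i$ of $\gamma$ on $\Gamma_{k+q'}$, in the order of travel. Choose it so that $\gamma$ visits $H_i$ again further along that portion, at distance at least $10r_3$.

Let $\alpha_i,\beta_i$ be the distances from $A$ and $A'$ to $H_i$. By (G2), $L\le\alpha_i+\beta_i+O(\varepsilon_2)$. So every visit of $\gamma$ to $H_i$ occurs at length $\alpha_i+O(\varepsilon_2)$ from its start. The distance from $A$ to $M_i$ is also $\alpha_i+O(\varepsilon_2)$. The first pattern joins $M_0$ to $M_1$, and hence
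$$|\gamma[t_0,t_1]|\le\varepsilon_1\ell_1+O(\varepsilon_2).$$

A path of length $O(\varepsilon_1)$ between the straight portions of $H_{i-1}$ and $H_i$ contains a subpath from $B(u_i,r)$ to $B(v_i,r)$, inside $S_i$, that avoids the tubes. The modification multiplies the length of this subpath by at least $\varepsilon_1$. Therefore
$$|\gamma[t_1,t_2]|\ge\varepsilon_1\tau_2\ell_2 .$$

Call the shadowing *accurate* if $\sum b_l$ and $\max|J_l|$ are much smaller than $\varepsilon_2w_S/K_2$ for all the squares under consideration. In that case (G1) shows that $\pi$ displaces the points of $\gamma$ in the corridor by much less than $r_3/16$. The preceding argument, at depth $N'$, gives
$$f(t_0,t_1)\ge\varepsilon_1\tau_1\ell_1 .$$

Next, by (8.1), $\Pi$ has a subpath of length $O(\varepsilon_2)$ and diameter at least $r_3$ starting at $\pi(t_i)$. It crosses the inner loop of the cell $v$ of level $k+q'+4$ nearest to $t_i$. Two adjacent quadrants of $v$ lie in $H_i$, so $y_v=O(\varepsilon_2)$. By Lemma 5, $\pi(t_i)$ is joined to $M'_i$ at cost $O(\varepsilon_2)$. The second pattern joins $M_1'$ to $M_2'$, and so
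$$f(t_1,t_2)\le\varepsilon_1\ell_2+O(\varepsilon_2).$$

Define the plane vectors $z_i=\big(|\gamma[t_{i-1},t_i]|,\,f(t_{i-1},t_i)\big)$ for $i=1,2$. Their Euclidean norms are at least $c\,\varepsilon_1w$. Since $\tau_1\tau_2>1+\eta$, their angle is bounded below once $\varepsilon_2/\varepsilon_1$ is small. With $\varepsilon_1,\varepsilon_2$ now fixed,
$$\|z_1\|+\|z_2\|-\|z_1+z_2\|\ge cw.\tag{8.3}$$

Let $\mathcal C_S$ be the set of modified environments obtained in this way. Given $\mathcal F$, the modification is a bounded shift of boundedly many Gaussian variables, which are bounded on (G1). So $\mathbf P(\mathcal C_S\mid\mathcal F)\ge c$ on $\mathcal U$. On $\mathcal C_S$ we have $L\le\alpha+\beta+w$ and $|\gamma\cap S|\ge cw$. With (8.2) this gives
$$\mathbf E\sum_S\mathbf 1_{\mathcal C_S}\frac{w_S}L\ge c,\qquad\sum_S\mathbf 1_{\mathcal C_S}\frac{w_S}L\le C.\tag{8.4}$$

*Step 4: counting oscillations.* Cut $\gamma$ at all its vertices on $\Gamma_k$. Let $\Psi_k$ be the sum, over the resulting subpaths $\gamma[t,t']$, of the norm of $(|\gamma[t,t']|,f(t,t'))$. By the triangle inequality, refining a partition increases this sum. Moreover
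$$\Psi_k\le L+|\Pi|\le CL .$$
On $\mathcal C_S$ the points $t_0,t_1,t_2$ lie in a single subpath of the partition of level $k$, and they are cut points at level $k+q'$. If the shadowing is accurate, (8.3) gives
$$\Psi_{k+q'}-\Psi_k\ge c\sum_S\mathbf 1_{\mathcal C_S}w_S .$$

Sum over the levels $k\in[k_1,k_1+n_2]$ in a progression of step $q'$. By (8.4), the right sides add up to at least $cn_2L$ with probability at least $c$. For fixed $n_2$, Proposition 13 and Proposition 12(b) show that the shadowing can be taken accurate with probability tending to one as $n_1\to\infty$. Hence $cn_2\le C$, which is false for large $n_2$. ∎

## 9. Convergence and stationarity

*Proof of convergence in Theorem 1.* Fix a problem and $\eta>0$. Take the data of Proposition 15. For each $m$, take $n\in[n_1,n_1+n_2]$ from Proposition 16, and put $\tau_1=\tau(n,n+m)$ and $\tau_2=\tau(n+m,n)$. There is $N_1$, independent of $m$, such that for all $N\ge N_1$
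$$\mathbf P\Big(\frac1{\tau_2+\eta}\le\frac{L_{N+m}}{L_N}\le\tau_1+\eta\Big)\ge1-2\eta,\qquad\tau_1\tau_2\le1+\eta .$$

For small $\eta$, tightness bounds $\tau_1$ and $\tau_2$ from below, and hence from above. So $\log(L_{N+m}/L_N)$ is within $C\eta$ of $\log\tau_1$ with probability at least $1-2\eta$. The variables $\log L_N$ are bounded in $L^2$, so
$$|\mathbf E\log L_{N+m}-\mathbf E\log L_N-\log\tau_1|\le C\sqrt\eta\qquad(N\ge N_1).$$
Sum this along $N,N+m,N+2m,\dots$. Since $\mathbf E\log L_N$ is bounded, we get $|\log\tau_1|\le C\sqrt\eta$. Thus $\log L_N$ is Cauchy in probability, and $L_N$ has a finite positive limit.

Now let $x\ne y$ be in $V_\infty$. Take $U=\Sigma$ and small squares $A\ni x$, $A'\ni y$ of level $k_0$. The ends of a shortest path from $A$ to $A'$ can be chosen independently of the variables below these squares. By Lemma 4,
$$0\le\lambda^nd_n(x,y)-L_n\le Y(\lambda^{k_0}W_A+\lambda^{k_0}W_{A'}),\tag{9.1}$$
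where $Y$ is tight uniformly in $n$ and $k_0$. Since $\lambda<1$, the right side tends to zero in probability as $k_0\to\infty$. Hence $\lambda^nd_n(x,y)$ converges to a finite positive limit. Symmetry and the triangle inequality pass to the limit. ∎

*Proof of (1.1).* The inequality $\le$ holds at each finite depth, so it holds in the limit. For the converse we may assume that $x,y$ are off the two midlines of $\Sigma$. Indeed, Lemma 4 shows that $D$ and the $D^{(i)}$ are continuous in probability on deterministic points. Choose $A,A'$ small and away from the midlines.

Apply Proposition 13 with $n'=n$ and a fixed large generation. Consider the indices that are exceptional or whose cell is centred on a midline. On each run of such indices, replace $\gamma$ by the corresponding nets and links. By Proposition 12(c), the added length is arbitrarily small with high probability, uniformly for large $n$. The new path meets the midlines only in terminal pieces of loops. The number of these loops is bounded independently of $n$, and all have $X_u\le K$.

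In each descent concerned, move the crossing to the midpoint of the base of its $i_0$-th block. This uses the two tails from that block, and the connections to the midpoint provided by its goodness. It costs at most $C2^{-i_0}$ times the largest weight of the cell. For large $i_0$ the total cost is small with high probability.

We have found an almost optimal path from $A$ to $A'$ that changes quadrant only at points of a finite set $F\subset V_\infty$ independent of $n$. The argument for (9.1) also applies to shortest paths with this restriction. So, with high probability, the restricted distance from $x$ to $y$ exceeds $\lambda^nd_n(x,y)$ by an arbitrarily small amount. The restricted distance is a minimum over finitely many chains through $F$, and it converges to the corresponding minimum in (1.1). ∎

## 10. Studying the limit metric

*Proof of Theorem 2.* Since $\ell^\sigma$ norms decrease with $\sigma$, the function $\chi(\sigma)/\sigma$ is non-increasing. The bound on $M_n$ shows that $\chi$ is continuous. So $\{\chi>0\}$ is an interval $(0,\sigma_*)$.

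Let $t>\sigma\sqrt{2\log2}$. The expected number of squares of level $n$ in $[-2,3]^2$ with $W_S\le e^{-tn}$ is $o(2^n)$. A crossing has at least $2^n$ edges, so $\chi\ge\log2-\sigma\sqrt{2\log2}$. This gives the lower bound on $\sigma_*$.

Suppose that $d_n(x,y)/a_n$ is tight, with $x$ interior. For large $j$, take the $3\times3$ block around a square of level $j$ containing $x$. By Harris' inequality, its nine values $W_S$ all exceed $e^{\sqrt j}$ with probability at least $c>0$. Independently, its relative crossing length is at least $a_{n-j}$ with probability at least $1/2$. So $e^{\sqrt j}a_{n-j}\le Ca_n$, with $C$ independent of $j$ and $n$. A single large $j$ gives $a_n\ge2a_{n-j}$, and hence $\chi>0$. ∎

*Proof of Theorem 3.* Fix $x,y\in V_\infty$ and small squares $A,A'$ around them. Apply Proposition 13 with $n'=n$ and a fixed large generation. By Proposition 12(b), all the intervals $J_l$ and their nets are short with high probability.

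Take the interval containing the midpoint of $\gamma$. Its net contains an arc of a quadrant of weight at most $y_u$. This arc is joined, at cost at most $Cy_u$, to the midpoint of the base of a first block. That point belongs to a finite set of dyadic points independent of $n$. Together with (9.1), this gives in the limit a point $z\in V_\infty$ for which $D(x,z)$ and $D(z,y)$ are arbitrarily close to $D(x,y)/2$. A complete metric space with approximate midpoints is a length space [BBI, §2.4].

Now fix a dyadic square $S_0\subset\Sigma$. Let $S$ be its subsquare of level $k$ with the largest $W_S$. By the law of large numbers for the maximum of a branching random walk [Bi], $W_S=e^{(\gamma_{\rm BRW}+o(1))k}$. The variables below $S$ are independent of its choice. So by (4.3), the distance from its centre to one of its corners is at least $\lambda^kW_S/Z$, with $Z$ tight. In the supercritical regime this tends to infinity in probability, and $S_0$ has infinite diameter almost surely.

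Finally, a straight path gives $\chi\le\log2+\sigma^2/2$. This is less than $\gamma_{\rm BRW}$ just above $\sigma=(2-\sqrt2)\sqrt{\log2}$. The monotonicity of $\chi/\sigma$ extends the inequality $\chi<\gamma_{\rm BRW}$ to all larger $\sigma$. ∎

## References

- [BB] M. Barlow, R. Bass, The construction of Brownian motion on the Sierpinski carpet, *Ann. Inst. H. Poincaré Probab. Statist.* 25 (1989).
- [BBI] D. Burago, Y. Burago, S. Ivanov, *A Course in Metric Geometry*, AMS, 2001.
- [Bi] J. D. Biggins, The first- and last-birth problems for a multitype age-dependent branching process, *Adv. Appl. Probab.* 8 (1976).
- [BKS] I. Benjamini, G. Kalai, O. Schramm, First passage percolation has sublinear distance variance, *Ann. Probab.* 31 (2003).
- [BS] I. Benjamini, O. Schramm, KPZ in one dimensional random geometry of multiplicative cascades, arXiv:0806.1347.
- [Ch] S. Chatterjee, *Superconcentration and Related Topics*, Springer, 2014.
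- [DDDF] J. Ding, J. Dubédat, A. Dunlap, H. Falconet, Tightness of Liouville first passage percolation for $\gamma\in(0,2)$, arXiv:1904.08021.
- [DG1] J. Ding, E. Gwynne, Tightness of supercritical Liouville first passage percolation, arXiv:2005.13576.
- [DG2] J. Ding, E. Gwynne, Uniqueness of the critical and supercritical Liouville quantum gravity metrics, *Proc. London Math. Soc.* 126 (2023).
- [DGo] J. Ding, S. Goswami, First passage percolation on the exponential of two-dimensional branching random walk, arXiv:1511.06932.
- [DGS] J. Ding, E. Gwynne, A. Sepúlveda, The distance exponent for Liouville first passage percolation is positive, *Probab. Theory Related Fields* 181 (2021).
- [EFW] A. Eskin, D. Fisher, K. Whyte, Coarse differentiation of quasi-isometries I, *Ann. of Math.* 176 (2012).
- [GM] E. Gwynne, J. Miller, Existence and uniqueness of the Liouville quantum gravity metric for $\gamma\in(0,2)$, arXiv:1905.00383.
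- [KKT] M. Khristoforov, V. Kleptsyn, M. Triestino, Stationary random metrics on hierarchical graphs via $(\min,+)$-type recursive distributional equations, arXiv:1310.6116.
- [T] M. Talagrand, On Russo's approximate zero-one law, *Ann. Probab.* 22 (1994).
- [vdBK] J. van den Berg, H. Kesten, Inequalities for the time constant in first-passage percolation, *Ann. Appl. Probab.* 3 (1993).
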